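\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\PG}{\mathsf{PG}}
\newcommand{\AG}{\mathsf{AG}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RRR}{\mathcal{R}(3)}

\title[Embeddings of unitals and Steiner systems]{Embeddings of unitals and Steiner systems in a projective plane over a field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Unital, Steiner system, projective embedding, maximal arc, logarithmic vector field}
\subjclass[2020]{51E20, 05B05, 14N20}

\begin{document}

\begin{abstract}
We show that if an arbitrary unital of order $n\geq 3$ is embedded in a projective plane over a field, then $n$ is a prime power and the image lies in a subplane of order $n^2$. The only exception is the smallest Ree unital. More generally, for $k\geq 7$ and $v\leq k^3$, every $2$-$(v,k,1)$ design embedded in such a plane is a projective space, an affine space, or a maximal arc or unital of a finite subplane. No automorphisms are assumed. The proof recovers the Frobenius map of the subplane from a vector field tangent to the dual line arrangement.
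\end{abstract}

\maketitle

\section{Introduction}

A $2$-$(v,k,1)$ \textit{design}, or \textit{Steiner system}, consists of $v$ points and a family of $k$-subsets, called blocks, such that any two points lie in exactly one block. We always assume $v>k$. An \textit{embedding} in a projective plane maps points to points and blocks to lines injectively, preserving incidence and non-incidence. A \textit{unital} of order $n$ is a $2$-$(n^3+1,n+1,1)$ design. A \textit{maximal arc} of degree $k$ in a finite plane is a nonempty point set that meets every line in $0$ or $k$ points.

Which unitals can be embedded in which planes is an old question. Some hypothesis on the plane is needed, since by a recent result every finite partial plane embeds in a finite projective plane \cite{EEW}. For the planes $\PG(2,F)$ over a field $F$, the answer is known for the two families of $2$-transitive unitals. Korchm\'aros, Siciliano and Sz\H{o}nyi \cite{KSS} proved that the hermitian unital of order $q$ has only its natural embedding in $\PG(2,q^2)$. Grundh\"ofer, Stroppel and Van Maldeghem treated hermitian unitals over arbitrary fields \cite{GSV1}, and also embeddings in which every block is assumed to be a subline \cite{GSV2}.

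The embeddings of the Ree unitals $\mathcal{R}(q)$ were studied by L\"uneburg \cite{Lu}, Gr\"uning \cite{Gr} and Montinaro \cite{Mo}. Nagy \cite{Na} proved that $\mathcal{R}(q)$ embeds in $\PG(2,F)$ exactly when $q=3$ and $\FF_8\subseteq F$. His proof relies on special configurations in $\RRR$ and on the maximal subgroups of the Ree groups. The embedding of $\RRR$ is unusual, as neither the order of the plane nor its characteristic matches the order of the unital.

In this paper we show that no other unital of order at least $3$ behaves in this way.

\begin{theorem}\label{thm:unital}
Let $\mathcal{U}$ be a unital of order $n\geq 3$, let $F$ be a field, and let $\varphi:\mathcal{U}\to\PG(2,F)$ be an embedding. Then one of the following holds:
\begin{enumerate}[(i)]
\item $n$ is a prime power, $\FF_{n^2}\subseteq F$, and the image of $\varphi$ lies in a subplane of order $n^2$.
\item $\mathcal{U}\cong\RRR$, $\FF_8\subseteq F$, and the image of $\varphi$ lies in a subplane of order $8$.
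\end{enumerate}
\end{theorem}

Thus the unitals of order $6$, such as Mathon's \cite{Ma}, embed in no plane over a field. By the classifications of the unitals in $\PG(2,9)$ and $\PG(2,16)$ \cite{PR,BBPW}, exactly three unitals of order $3$ and exactly two of order $4$ do embed. The nonexistence result of \cite{Na} also follows. Indeed, an embedding of $\mathcal{R}(q)$, $q>3$, forces characteristic $3$, and so puts the subdesign $\RRR$ into $\PG(2,9)$, which is impossible by \cite{Gr}. The assumption $n\geq 3$ is necessary, since the unital $\AG(2,3)$ of order $2$ embeds in $\PG(2,\mathbb{C})$.

Theorem \ref{thm:unital} is part of a classification of Steiner systems.

\begin{theorem}\label{thm:steiner}
Let $S$ be the point set of a $2$-$(v,k,1)$ design $\mathcal{D}$ embedded in $\PG(2,F)$. Suppose that $k\geq 7$ and $v\leq k^3$, or that $k\geq 4$ and $v\leq (k-1)^3+1$. Then $F$ has characteristic $p>0$, and one of the following holds:
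\begin{enumerate}[(i)]
\item $S$ is a subplane of order $k-1$, or a subplane of order $k$ with a line removed.
\item $p=2$ and $S$ is a maximal arc of a finite subplane.
\item $S$ is a unital in a subplane of order $(k-1)^2$.
\item $\mathcal{D}$ is the design of points and lines of $\PG(3,s)$ or $\AG(3,s)$, where $s$ is a power of $p$.
\end{enumerate}
\end{theorem}

All four cases occur; for (iv), project from a generic point (see also \cite{KST}). The existence of the finite subplane does not even require blocks of equal size.

\begin{theorem}\label{thm:SG}
Let $n\geq 5$, and let $S$ be a finite non-collinear subset of $\PG(2,F)$ such that every line through two points of $S$ contains at least $n+1$ points of $S$. If $|S|<n^3+n^2$, then $S$ lies in a finite subplane of order less than $1+(|S|-1)/n$.
\end{theorem}

The bound on $|S|$ is sharp for every prime power $n$. Over the rational function field $\FF_n(\tau)$, take the points $(a,b,c+e\tau)$ with $a,b,c,e\in\FF_n$ and $(a,b)\neq(0,0)$. There are $n^3+n^2$ of them, every joining line contains $n+1$ or $n^2$ of them, and they lie in no finite subplane.

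In characteristic $0$, Hirzebruch's inequality \cite{Hi} already excludes all these configurations. In characteristic $p$, the recent Szemer\'edi--Trotter bound of Lewko \cite{Le} (see also Miao and Xie \cite{MX}) implies $p=O(n^2)$ for an embedded unital of large order $n$, but it does not produce a subplane. Our starting point is the module of logarithmic vector fields of a line arrangement \cite{Sa,Sc,Zi}. We show that an element of least degree factors through a Frobenius map. Either the other factor is linear, and we obtain the subplane, or all but at most one of the points lie on a singular curve whose collinearities are those of a projective space. We do not classify the designs with $v>k^3$, and we leave open whether $\mathcal{R}(q)$, $q>3$, embeds in a non-desarguesian plane of order $q^2$.

The paper is organized as follows. Section \ref{sec:prelim} bounds the least degree of a logarithmic vector field, and Section \ref{sec:frob} finds the Frobenius map. Sections \ref{sec:nonlinear} and \ref{sec:curves} deal with the nonlinear case. The three theorems are proved in Section \ref{sec:proofs}.

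\section{Preliminaries}\label{sec:prelim}

Let $K$ be the algebraic closure of $F$. Throughout, $S$ is a non-collinear set of $v$ points of $\PG(2,F)$. A \textit{secant} is a line through two points of $S$. We assume that every secant contains at least $n+1$ points of $S$, where $n\geq 3$, and we put
\[r=(v-1)/n.\]
Each point of $S$ lies on at least $n+1$ secants. Hence $r\geq n+1$, and the points of $S$ off any given line include a frame. We call $S$ \textit{uniform} if every secant contains exactly $n+1$ points of $S$. In that case $r$ is the number of secants through a point of $S$.

We work mostly in the dual plane. A point of $S$ is represented by a linear form $\alpha$ on $V=K^3$, and gives a line $H=\ker\alpha$ of $\PG(V)$. Let $\A$ be the set of these $v$ lines. The secants become the intersection points $z$ of $\A$, which we call \textit{vertices}. If $m_z\geq n+1$ is the number of lines of $\A$ through $z$, then
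\begin{equation}\label{eq:count}
\sum_{z\in H}(m_z-1)=v-1\quad(H\in\A),\qquad \sum_z m_z(m_z-1)=v(v-1).
\end{equation}

A \textit{vector field} of degree $j$ is a triple $\theta$ of forms of degree $j$ in $x=(x_0,x_1,x_2)$, regarded as a map $V\to V$. It is \textit{tangent} to $H$ if $\theta(H)\subseteq H$, and \textit{logarithmic} if it is tangent to all $H\in\A$. The fields $h(x)x$ are \textit{trivial}. Let $d$ be the least degree of a nontrivial logarithmic field. Since the lines of $\A$ are not concurrent, $d\geq 1$. We write $\partial_\xi$ for the derivative in the direction $\xi\in V$.

The next lemma combines the known Chern classes of the logarithmic bundle \cite{Sc} with Schwarzenberger's argument \cite{Sw}. We give a proof valid in every characteristic.

\begin{lemma}\label{lm:chern}
We have $2d<nr$ and $\beta(d)\geq 0$, where
\[\beta(X)=X^2-nrX+\frac{n^2r(r-1)}{n+1}.\]
\end{lemma}
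\begin{proof}
Let $\mathcal{T}$ be the kernel of the map $\OO^3\to\bigoplus_{H\in\A}\OO_H$, $\theta\mapsto(\alpha(\theta)|_H)$, of sheaves on $\PG(V)$. It is reflexive, hence locally free. The cokernel is supported at the vertices. In affine coordinates centred at a vertex $z$, the map is graded. Its image in degree $j$ consists of the values of all binary forms of degree $j+1$ at the $m_z$ directions. So the cokernel has length $\sum_{j\geq0}\max(m_z-j-2,0)=\binom{m_z-1}{2}$ at $z$.

The field $x$ vanishes nowhere, so $\E=\mathcal{T}/\OO(-1)x$ is a vector bundle of rank $2$. The sections of $\E(j)$ are the logarithmic fields of degree $j$ modulo the trivial ones. Put $c=\sum_z(m_z-1)-(v-1)$. By \eqref{eq:count},
\begin{align*}
\chi(\E(j))&=3\binom{j+2}{2}-\binom{j+1}{2}-v(j+1)+\sum_z\binom{m_z-1}{2}\\
&=\Bigl(j+2-\frac v2\Bigr)^2+\frac{(v-1)^2-4c-1}{4}.
\end{align*}
By Riemann--Roch, $c_1(\E)=1-v$ and $c_2(\E)=c$. Again by \eqref{eq:count},
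\[c\leq\frac{v(v-1)}{n+1}-(v-1)=\frac{n^2r(r-1)}{n+1}<\frac{(v-1)^2}{4}.\]
Hence $\chi(\E(j))>0$ for $j=\lfloor v/2\rfloor-1$. Serre duality gives $h^2(\E(j))=h^0(\E(v-4-j))\leq h^0(\E(j))$. Thus $\E(j)$ has a nonzero section, and $2d\leq 2j<nr$. By the minimality of $d$, a nonzero section of $\E(d)$ has finitely many zeros. Therefore $0\leq c_2(\E(d))=d^2-nrd+c\leq\beta(d)$.
\end{proof}

\begin{corollary}\label{co:range}
Suppose that one of the following holds:
\begin{enumerate}[(a)]
\item $S$ is uniform and $v\leq n^3+1$.
\item $n\geq 5$ and $v<n^3+n^2$.
\item $S$ is uniform, $n\geq 6$ and $v\leq(n+1)^3$.
\end{enumerate}
Then $d<r+1$, so that $d\leq r$ if $S$ is uniform. Moreover, $3d<v$ and $d<2n(n-1)$.
\end{corollary}
\begin{proof}
The function $\beta$ is strictly decreasing for $X\leq nr/2$, and
\[(n+1)\beta(r)=r(r-n^2),\qquad (n+1)\beta(r+1)=r(r-2n^2+n+2)+n+1.\]
In case (a) we have $\beta(r)\leq 0$, so $d\leq r$. In cases (b) and (c) we have $r\leq 2n^2-n-4$, so $\beta(r+1)<0$ and $d<r+1$. Thus $d$ is at most $n^2$, $n^2+n$ and $n^2+3n+3$ in the three cases, and the last two inequalities follow.
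\end{proof}

\textit{From now on we assume that one of \textup{(a)}, \textup{(b)}, \textup{(c)} holds.}

\begin{lemma}\label{lm:vanish}
Let $\theta$ be a nontrivial logarithmic field of degree $d$.
\begin{enumerate}[(i)]
\item The three coordinates of $x\wedge\theta$ have no common factor.
\item Let $\Omega(x,\xi)$ be a form of bidegree $(a,l)$ that vanishes on $H\times H$ for all $H\in\A$. If $a\leq d$ and $l\leq 2$, then $\Omega=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $h$ be an irreducible common factor. The Koszul complex of $x_0,x_1,x_2$ is exact, so $x\wedge\theta=h\,(x\wedge\theta_1)$ for a nontrivial field $\theta_1$ of degree less than $d$. It is tangent to every line of $\A$ on which $h$ does not vanish identically. Suppose that $h=\alpha$ defines a line $H\in\A$, and let $z\in H$ be a vertex. The form $\det(z,x,\theta_1(x))$ vanishes on the other $m_z-1$ lines through $z$. On $H$, it is the product of $\alpha(\theta_1)$ and a linear form vanishing at $z$. So $\alpha(\theta_1)|_H$ has at least $\sum_{z\in H}(m_z-2)\geq\frac23(v-1)>d$ zeros, counted with multiplicity, and is zero. In either case $\theta_1$ is logarithmic, a contradiction.

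(ii) For any form $h$ of degree $d-1$, the form $\Omega(x,\theta+hx)$ has degree at most $3d<v$ and vanishes on all lines of $\A$. So it is zero. Hence, over $K(x)$, the linear form $\omega=\det(x,\xi,\theta(x))$ in $\xi$ divides $\Omega$. By (i) and Gauss's lemma, $\omega$ divides $\Omega$ in $K[x,\xi]$. But $\omega$ has degree $d+1>a$ in $x$.
\end{proof}

\section{The Frobenius map of the arrangement}\label{sec:frob}

In characteristic $p>0$, we write $x^s=(x_0^s,x_1^s,x_2^s)$ for a power $s$ of $p$.

\begin{proposition}\label{pr:frob}
The field $K$ has characteristic $p>0$. There are a power $s>1$ of $p$ and a triple $\Psi$ of coprime forms of degree $\delta=d/s$, not all $p$-th powers, such that $\theta(x)=\Psi(x^s)$ is a nontrivial logarithmic field.
\end{proposition}
\begin{proof}
Let $\theta$ be a nontrivial logarithmic field of degree $d$. If $x,\xi\in H\in\A$, then $\partial_\xi\theta(x)\in H$. By Lemma \ref{lm:vanish}(ii),
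\[\det(x,\xi,\partial_\xi\theta(x))=0\]
identically. Consider the $K(x)$-linear maps $\xi\mapsto\partial_\xi\theta$ and $\xi\mapsto\xi$, with values taken modulo $x$. They are proportional at each $\xi$, and the second has rank $2$. So the first is a scalar multiple of the second, that is,
\[\partial\theta_i/\partial x_j=x_i\eta_j\quad(i\neq j),\qquad \partial\theta_i/\partial x_i=h+x_i\eta_i,\]
with $h,\eta_j\in K(x)$. The first equations show that the $\eta_j$ are polynomials, and then $h$ is a form of degree $d-1$.

Replace $\theta$ by $\theta-hx$. Then $\mathrm{d}\theta_i=x_i\zeta$ for a single $1$-form $\zeta$. Differentiation gives $\mathrm{d}x_i\wedge\zeta=-x_i\,\mathrm{d}\zeta$, whence $(x_j\,\mathrm{d}x_i-x_i\,\mathrm{d}x_j)\wedge\zeta=0$ for all $i,j$. The forms in parentheses span a space of dimension $2$ over $K(x)$, so $\zeta=0$. Thus all partial derivatives of $\theta$ vanish. As $d\geq1$, the characteristic is positive and $\theta$ is a polynomial in $x^p$. Take $s$ as large as possible. The coordinates of $\Psi$ are coprime by Lemma \ref{lm:vanish}(i).
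\end{proof}

We fix $s$, $\delta$, $\Psi$ and $\theta$. A prime denotes the image under $x\mapsto x^s$, as in $H'$, $z'$ and $\A'$, and $\alpha'$ is the linear form with $\alpha'(x^s)=\alpha(x)^s$. Thus
\[\Psi(H')\subseteq H\qquad\text{for all }H\in\A.\]
The arrangement $\A'$ is obtained from $\A$ by an automorphism of $K$, so Lemma \ref{lm:vanish}(ii) holds for $\A'$ as well. By Euler's identity,
\[\det(\Psi(y),\partial_\xi\Psi(y),\partial_\eta\Psi(y))=\rho(y)\det(y,\xi,\eta)\]
for a form $\rho$ of degree $3\delta-3$. We have $\rho(y)\neq0$ exactly where the rational self-map $\Psi$ of $\PG(V)$ is defined and has invertible differential.

\begin{lemma}\label{lm:etale}
We have $s\geq n$ and $\rho\neq 0$. No nonzero form of degree at most $3\delta-3$ vanishes at all vertices of $\A'$.
\end{lemma}
\begin{proof}
The vector $\Psi\wedge\partial_\xi\Psi$ is nonzero. Otherwise each partial derivative of $\Psi$ would be a polynomial multiple of $\Psi$, hence zero. Call $H'\in\A'$ \textit{good} if this vector does not vanish identically on $H'\times H'$. Its bidegree is $(2\delta-1,1)$, so a good line exists by Lemma \ref{lm:vanish}(ii).

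On a good line $H'$, choose an affine parameter with no vertex at infinity, and write $\Psi=(f,g)$ in a basis of $H$. The Wronskian $W$ of $f$ and $g$ is nonzero and has degree at most $2\delta-2$. We bound its order at a vertex by Ziegler's restriction argument \cite{Zi}. Let $z\in H$ be a vertex, and choose coordinates with $z=(1,0,0)$ and $H:x_2=0$. Then $x_1\theta_2-x_2\theta_1$ vanishes on the $m_z$ lines through $z$, and $x_2^s$ divides $\theta_2$. Dividing by $x_2$ and restricting to $H$, we see that $x_1^{m_z-1}$ divides $\theta_1|_H$. So a nontrivial linear combination of $f$ and $g$ vanishes at $z'$ to order at least $\lceil(m_z-1)/s\rceil$. Counting the zeros of $W$, we get
\begin{equation}\label{eq:wr}
\sum_{z\in H}\Bigl(\Bigl\lceil\frac{m_z-1}{s}\Bigr\rceil-1\Bigr)\leq 2\delta-2.
\end{equation}

Suppose that $s<n$. Then each summand is at least $1$ and at least $(m_z-1)/(2s)$. If $S$ is uniform, this gives $r\leq2\delta-2<d$. If $n\geq5$, it gives $nr\leq 4d-4s<4r$. Both are impossible, so $s\geq n$.

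Next, $H$ has at least $3\delta$ vertices. If $S$ is uniform, their number is $r\geq s\delta$. If $n\geq 5$, then by \eqref{eq:wr} their number is at least
\[\frac{nr}{s}-2\delta+2>\frac{n(d-1)}{s}-2\delta+2>(n-2)\delta.\]
So $W(z')\neq0$ for some vertex $z\in H$. Then $\Psi$ is defined at $z'$, maps it to $z$, and has nonzero differential there. This differential maps each of $m_z>2$ distinct directions into the corresponding direction at $z$, which a map of rank $1$ cannot do. Hence $\rho\neq0$.

Finally, $\rho$ vanishes on every line of $\A'$ that is not good. So there are at least $v-3\delta+3>3\delta$ good lines. A form of degree at most $3\delta-3$ through all vertices vanishes on each of them, and is zero.
\end{proof}

\begin{proposition}\label{pr:linear}
If $\delta=1$, then $\FF_s\subseteq F$ and $S$ lies in a subplane of $\PG(2,F)$ of order $s=d$.
\end{proposition}
\begin{proof}
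Since $\rho\neq0$, the map $\theta$ is a semilinear bijection of $V$ with respect to $a\mapsto a^s$. By Lang's theorem \cite{La}, $V$ has a basis of fixed vectors, in which $\theta(x)=x^s$. Every line of $\A$ is invariant, hence defined over $\FF_s$. So a projectivity of $\PG(2,K)$ maps $S$ into $\PG(2,s)$. Now choose a frame in $S$ as the coordinate frame of $\PG(2,F)$. Then $S\subseteq\PG(2,s_0)$, where $\FF_{s_0}=F\cap\FF_s$. The field $x^{s_0}$ is logarithmic and nontrivial, so $s_0\geq d=s$.
\end{proof}

\section{Nonlinear maps that send many lines to lines}\label{sec:nonlinear}

In this section and the next, we assume $\delta\geq2$.

\begin{lemma}\label{lm:flat}
There are a power $q\geq n$ of $p$, a nonzero form $R$, and a $3\times3$ matrix $M$ of forms of some degree $e\geq1$ without common factor, such that
\begin{equation}\label{eq:flat}
R(y)\Psi(y)=M(y^q)\,y.
\end{equation}
\end{lemma}
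\begin{proof}
Write $\Psi(y+t\xi)=\sum_j\Psi_j(y,\xi)t^j$, and put $\Theta_j=\det(\Psi_0,\Psi_1,\Psi_j)$ for $j\geq2$. This form has degree $j+1$ in $\xi$ and at most $3\delta-3$ in $y$. At a vertex $z'$, the form $\Theta_j(z',\cdot)$ vanishes on at least $n+1$ lines. By Lemma \ref{lm:etale}, $\Theta_j=0$ for $2\leq j<n$.

\textit{Step 1: the osculating projectivity.} Suppose that $\Theta_j=0$ for $2\leq j<N$, where $N\geq3$. Let $\psi$ be the map $\Psi$ in affine coordinates $y=(y_1,y_2)$, let $L=K(y_1,y_2)$, and let $u=(u_1,u_2)$ be new variables. As $\rho\neq0$, there is $G\in\mathsf{PGL}(3,L)$ such that
\[g(u)=G^{-1}\psi(y+u)-y\in L[[u]]^2\]
has no constant term and has linear part $u$. Our hypothesis says that
\[\det\bigl(\Psi(y+u),\partial_\xi\Psi(y+u),\Psi(y+u+t\xi)\bigr)\equiv0\pmod{t^N}.\]
This is not affected by applying $G^{-1}$ or by multiplying $\Psi$ by a unit. Hence
\[\partial_\xi g(u)\wedge\bigl(g(u+t\xi)-g(u)\bigr)\equiv0\pmod{t^N}.\]
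Let $g_l$ be the first nonzero homogeneous part of $g(u)-u$, and suppose that $l<N$. Taking terms of lowest degree in $u$, we see that the coefficient of $t^j$ in $\xi\wedge g_l(u+t\xi)$ is zero for $2\leq j\leq l$. For $j=l$ this gives $g_l=h(u)u$, with $h$ a form of degree $l-1$. If $l=2$, we remove this term by changing $G$ by the projectivity $u\mapsto u/(1+h(u))$. If $l\geq3$, then $j=l-1$ gives $h(\xi)\,\xi\wedge u=0$, a contradiction. So we can choose $G$ such that
\begin{equation}\label{eq:osc}
G^{-1}\psi(y+u)\equiv y+u\pmod{(u_1,u_2)^N}.
\end{equation}
If all $\Theta_j$ were zero, the same argument would give $g(u)=u$, and $\psi$ would be a projectivity. As $\delta\geq2$, some $\Theta_j$ is nonzero.

\textit{Step 2: the case $n\geq4$.} Use \eqref{eq:osc} with $N=n$, and represent $G=G(y)$ by a matrix with one entry equal to $1$. Let $\varepsilon^2=0$ and $\xi\in K^2$. In \eqref{eq:osc} we may substitute $y+\varepsilon\xi$ for $y$, or $u+\varepsilon\xi$ for $u$. Since $N\geq4$, both $G(y+\varepsilon\xi)$ and $G(y)$ agree with $\psi$ to second order at $y+\varepsilon\xi$. A projectivity is determined by its expansion to second order, also over $L[\varepsilon]$. So $G(y+\varepsilon\xi)=G(y)$, and the entries of $G$ lie in $L^p$. They are not all constant, because $\psi(y)=G(y)y$.

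Let $q$ be the largest power of $p$ such that the entries lie in $L^q$. Then
\[G(y)^{-1}G(y+u)=I+u_1^qX_1+u_2^qX_2+\cdots,\]
where $X_1,X_2$ are matrices over $L^q$, not both scalar. This projectivity sends $y+u$ to the left side of \eqref{eq:osc}. If $q<n$, it follows that $\hat y=(1,y_1,y_2)$ satisfies $X_i\hat y=\lambda_i\hat y$ with $\lambda_i\in L$. Then $\lambda_i$, $\lambda_iy_1$ and $\lambda_iy_2$ all lie in $L^q+L^qy_1+L^qy_2$. Comparing coefficients of $y_1y_2$ in the monomial basis of $L$ over $L^q$, we get $\lambda_i\in L^q$, and then $X_i=\lambda_iI$. This contradiction shows that $q\geq n$. Clearing denominators in $\psi(y)=G(y)y$ gives \eqref{eq:flat}.

\textit{Step 3: the case $n=3$.} Here $s\delta<12$, so $\delta\leq3$. We have $\Theta_2=0$, and some $\Theta_j$ is nonzero. Hence $\delta=s=3$ and $\Theta_3\neq0$. Interchanging $y$ and $\xi$ in $\Theta_2=0$ gives $\det(\Psi_3,\Psi_2,\Psi_1)=0$. Since $\Psi_0,\Psi_1,\Psi_3$ are independent, $\Psi_2(y,\xi)=\Psi_1(\xi,y)$ is proportional to $\Psi_1(y,\xi)$.

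Write $\Psi_1=\gamma\Phi$, where the coordinates of $\Phi$ are coprime. Then $\Phi(\xi,y)$ is a constant multiple of $\Phi(y,\xi)$, and $\Phi$ is not constant because $\rho\neq0$. As $\Psi_1$ has bidegree $(2,1)$, the bidegree of $\Phi$ is $(1,1)$, and $\gamma$ is a linear form in $y$, say $y_0$. So $y_0$ divides all partial derivatives of $\Psi$. Therefore $\Psi=Ay^3+y_0^2By$ with constant matrices $A$ and $B$, and $y_0\Psi$ has the form \eqref{eq:flat} with $q=3$.
\end{proof}

\begin{proposition}\label{pr:bilinear}
In \eqref{eq:flat} we have $\det M\neq0$, $e=1$, $q=s$ and $\deg R\leq1$. In particular, $d\geq s^2$. The matrix $M(y^s)$ has rank at most $1$ where $R(y)=0$.
\end{proposition}
\begin{proof}
Differentiating \eqref{eq:flat} gives
\[M(y^q)\xi=(\partial_\xi R)\Psi+R\,\partial_\xi\Psi.\]
Hence $\det M(y^q)=R^3\rho\neq0$. Moreover, $R$ is squarefree, as a repeated factor would divide all entries of $M(y^q)$, and $M(y^q)$ has rank at most $1$ where $R=0$. So $M$ has rank at most $1$ along a reduced curve of degree $\deg R$. The square of its equation divides $\det M$, whence $2\deg R\leq3e$ and
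\[\delta=qe+1-\deg R\geq(q-\tfrac32)e+1.\]
If $e\geq2$, then $d=s\delta\geq n(2n-2)$, contrary to Corollary \ref{co:range}. So $e=1$, $\deg R\leq1$ and $\delta\geq q$. Now $s$ and $q$ are powers of $p$, both at least $n$, with $sq\leq d<2n^2$. They must be equal.
\end{proof}

Write $H''=(H')'$. For $H=\ker\alpha\in\A$, the form $\alpha M(y^s)y$ vanishes on $H'$. In coordinates $t_1,t_2$ on $H'$, the four monomials $t_it_j^s$ are distinct. Therefore
\begin{equation}\label{eq:bil}
\alpha M(w)y=0\qquad\text{for all }y\in H',\ w\in H''.
\end{equation}
The first part of the next proof is a special case of the classification of spaces of matrices of rank at most $2$ \cite{At}.

\begin{proposition}\label{pr:curve}
There is a linear map $\kappa:V^*\to V$ of rank $2$ such that the curve
\[\Gamma:\ \alpha'(\kappa(\alpha))=0\]
of degree $s+1$ contains all points of $S$, with at most one exception. If $S$ is uniform, there is no exception.
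\end{proposition}
\begin{proof}
The matrices $M(w)$ are not all proportional, since the entries of $M$ are coprime. We claim that $M(w_0)\neq0$ for $w_0\neq0$. Otherwise, whenever $w_0\notin H''$, equation \eqref{eq:bil} holds for all $w\in V$. Then every invertible $M(w)$ sends $\alpha$ to a multiple of $\alpha'$, for all points $\alpha$ of $S$ off one line. These points include a frame, so all $M(w)$ are proportional, a contradiction.

For $\alpha\in V^*$, let $N_\alpha$ be the bilinear form $\alpha M(w)y$ in $y$ and $w$. By \eqref{eq:bil}, the cubic form $\det N_\alpha$ vanishes on $S$. Hence it vanishes on every secant, and is zero. The generic rank of $N_\alpha$ is $2$, again because the $M(w)$ are not all proportional. Let $\kappa(\alpha)$ and $\kappa^*(\alpha)$ be triples of coprime forms spanning the generic kernels of $N_\alpha$ in $y$ and in $w$. The adjugate of $N_\alpha$ is a polynomial multiple of $\kappa\otimes\kappa^*$, so $\deg\kappa+\deg\kappa^*\leq2$. Now $\kappa$ is not constant since $\det M\neq0$, and $\kappa^*$ is not constant by the claim. So $\kappa$ is linear, of rank at least $2$.

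The identity $\alpha M(w)\kappa(\alpha)=0$ says that $M(w)\kappa$ is alternating. Hence $\kappa$ has rank $2$. Moreover, $M(w)\kappa=\mu(w)\kappa_0$, where $\mu$ is a nonzero linear form and $\kappa_0$ is a fixed alternating map with kernel $\ker\kappa$. Let $\lambda$ be a linear form whose kernel is the image of $\kappa$. Then there are constant matrices $A,B$ with
\[M(w)y=\lambda(y)Aw+\mu(w)By,\]
and $M(w)$ has rank at least $2$ if $\mu(w)\neq0$.

Let $\alpha$ be a point of $S$ off $\Gamma$, and let $H=\ker\alpha$. Then $\kappa(\alpha)\neq0$ and $H'\neq\ker\lambda$. For $w\in H''$, the linear form $\alpha M(w)$ is a multiple of $\alpha'$ and vanishes at $\kappa(\alpha)$, so it is zero. Hence $\mu(w)\,\alpha\kappa_0=0$, which gives $H''=\ker\mu$. Thus there is at most one such point.

On $H'$ we now have $R\Psi=\lambda(y)Ay^s$. This is not identically zero, as otherwise $\mu$ would divide $M$. If $R$ were linear, the last assertion of Proposition \ref{pr:bilinear} would force its zero set to be $H'$. So $R$ is constant and $d=s^2+s$. At each vertex, $\theta(x)$ is proportional to $x$. So the vertices on $H$ are zeros of $\lambda(x^s)$ or of the nonzero binary form $x\wedge Ax^{s^2}$, and there are at most $s^2+2<d$ of them. This is impossible if $S$ is uniform.
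\end{proof}

\section{Point sets on singular curves of degree $s+1$}\label{sec:curves}

We denote the point of $S\setminus\Gamma$, if there is one, by $P_0$. The normal forms of curves like $\Gamma$ are known \cite{Ho}, and in our case they are quickly found. The equation of $\Gamma$ is $a_1^sb_1+a_2^sb_2=0$, where $\langle a_1,a_2\rangle$ and $\langle b_1,b_2\rangle$ are $2$-dimensional spaces of linear forms. If they coincide, Lang's theorem gives type III below. Otherwise they are $\langle X,Y\rangle$ and $\langle X,Z\rangle$ in suitable coordinates. Rescaling $Y,Z$ and adding multiples of $X$ to them, we reach type I if $Y^sZ$ occurs in the equation, and type II if it does not.
\[
\begin{array}{c|l|l}
\text{type}&\text{equation of }\Gamma&\FF_s\text{-subspace }U\text{ of }K^3\\ \hline
\text{I}&X^{s+1}-Y^sZ=0&\{(a^s,a,a^{s^2})\mid a\in K\}\\
\text{II}&X(X^{s-1}Z-Y^s)=0&\{(b,a,a^s)\mid a\in K,\ b\in\FF_s\}\\
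\text{III}&X^sY-XY^s=0&\{(b,c,a)\mid a\in K,\ b,c\in\FF_s\}
\end{array}
\]

Let $\Sigma$ be the projective space of $U$ over $\FF_s$; it maps naturally to $\Gamma$. Let $\Gamma^\circ$ be obtained from $\Gamma$ by removing $(0,0,1)$ and, in types I and II, also $(0,1,0)$. Each point of $\Gamma^\circ$ has exactly one preimage, so we regard $\Gamma^\circ$ as a subset of $\Sigma$. In types I and II it is all of $\Sigma$. In type III its complement is a subspace. The preimage of a linear component of $\Gamma$ is a hyperplane of $\Sigma$.

In types I and II the removed points are not in $S$. Indeed, a line through such a point, unless it is a component of $\Gamma$, contains at most one more point of $\Gamma$, hence at most three points of $S$. So in all types $S^\circ=S\cap\Gamma^\circ$ has at least $v-2$ points.

Suppose that two points of $\Gamma^\circ$ span a line $\ell\not\subseteq\Gamma$ of the plane. The line joining them in $\Sigma$ gives $s+1$ distinct points of $\ell\cap\Gamma$. By B\'ezout's theorem, this line of $\Sigma$ is exactly $\ell\cap\Gamma$.

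\begin{proposition}\label{pr:proj}
If $s=n$, then $v\geq n^3+n^2$. If, in addition, $S$ is uniform, then its design is $\PG(3,n)$.
\end{proposition}
\begin{proof}
Call a line of $\Sigma$ \textit{ordinary} if it lies in $\Gamma^\circ$ and spans a line of the plane that is not a component of $\Gamma$ and does not contain $P_0$. Since secants have at least $s+1$ points of $S$, an ordinary line through two points of $S$ lies in $S$. For $P\in\Gamma^\circ$, let $E_P$ be the preimage of the linear component through $P$, or the empty set if there is none. The subspace $E_P$ contains no ordinary line. All but at most one of the lines through $P$ outside $E_P$ are ordinary.

We have $v-1>n(d-1)\geq s^3-s$, so $|S^\circ|\geq s^3-s$. There is a point $Q\in S^\circ$ such that $E_Q\cup\{Q\}$ contains at most $|S^\circ|/s$ points of $S^\circ$. In types I and II, take $Q$ with $E_Q=\emptyset$. In type III, a secant missing $(0,0,1)$ shows that at least $s$ components meet $S^\circ$, and we take $Q$ on one of these with the fewest points. The number of ordinary lines through $Q$ that lie in $S$ is then at least
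\[\frac{(s-1)(s^2-1)}{s}-1>s+1.\]
So three of them, $L_1,L_2,L_3$, span a solid $\Sigma_3$.

Let $\Pi_i=\langle L_1,L_i\rangle$ for $i=2,3$. A point $P\neq Q$ of $\Pi_i\cap\Gamma^\circ$ is on at least $s-1\geq2$ ordinary lines of $\Pi_i$. One of them misses $Q$, and so meets $L_1$ and $L_i$ in distinct points. Hence $P\in S$. Now let $P\in\Sigma_3\cap\Gamma^\circ$, $P\notin L_1$. Of the $s^2+s+1$ lines of $\Sigma_3$ through $P$, at most $s+2$ are not ordinary, and $s+1$ meet $L_1$. Any of the remaining lines meets $\Pi_2$ and $\Pi_3$ in distinct points of $S$, so again $P\in S$. Finally, $\Sigma_3\setminus\Gamma^\circ$ is a subspace disjoint from $L_1$, so it has at most $s+1$ points. This proves $v\geq s^3+s^2$.

Let $S$ be uniform. A linear component of $\Gamma$ would contain at least $s^2$ points of $S$. So $\Gamma$ has type I, and $\Sigma_3$ is a subdesign. A point of $S\setminus\Sigma_3$ would lie on at least $|\Sigma_3|$ secants, which is incompatible with $v\leq(n+1)^3$. Hence $S=\Sigma_3$.
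\end{proof}

\begin{proposition}\label{pr:aff}
If $S$ is uniform and $s=n+1$, then its design is $\AG(3,s)$.
\end{proposition}
\begin{proof}
We have $v>nd\geq(s-1)s^2$, so $S$ is not covered by $s+1$ lines. Thus $\Gamma$ has type I or II, and $S\subseteq\Sigma$. Let $E$ be the preimage of the linear component in type II, and let $E=\emptyset$ in type I. Every line of $\Sigma$ not contained in $E$ meets $S$ in $0$, $1$ or $s$ points.

Three non-collinear points of $S$ span a plane $\Pi$ of $\Sigma$. One of them, say $Q$, is not in $E$. The two sides of the triangle through $Q$ contain $s$ points of $S$ each. So some line of $\Pi$, not through $Q$ and not in $E$, contains two, hence $s$, points of $S$. Therefore at least $s$ lines of $\Pi$ through $Q$ are secants.

Suppose that one line $\ell$ of $\Pi$ through $Q$ is not a secant. Then $C=\Pi\setminus(S\cup\ell)$ has $s$ points. Let $P\in\ell\setminus(E\cup\{Q\})$. Every other line of $\Pi$ through $P$ contains $0$, $s-1$ or $s$ points of $C$. So $C$ lies on a single line through $P$. This cannot hold for two choices of $P$.

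Hence $|S\cap\Pi|=s^2$. The remaining $s+1$ points of $\Pi$ meet every line of $\Pi$, so they form a line. Thus every triangle of the design generates an affine plane. By Buekenhout's theorem \cite{Bu}, a linear space with this property and with at least four points on each line is an affine space. Its dimension is $3$, because $(s-1)s^2<v\leq s^3$.
\end{proof}

\section{Embeddings of unitals and Steiner systems}\label{sec:proofs}

We no longer assume $\delta\geq2$.

\begin{proposition}\label{pr:subplane}
In cases \textup{(a)} and \textup{(b)} of Corollary \ref{co:range}, $d$ is a prime power, $\FF_d\subseteq F$, and $S$ lies in a subplane of order $d$.
\end{proposition}
\begin{proof}
Suppose that $\delta\geq2$. By Lemma \ref{lm:etale} and Proposition \ref{pr:bilinear}, we have $n^2\leq s^2\leq d\leq n^2+n$. So $s=n$, and Proposition \ref{pr:proj} gives $v\geq n^3+n^2$, a contradiction. Hence $\delta=1$, and Proposition \ref{pr:linear} applies.
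\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unital}]
The image $S$ of the points of $\mathcal{U}$ is uniform with $r=n^2$, so we are in case (a). By Proposition \ref{pr:subplane}, $S$ lies in a subplane of order $d\leq n^2$. Counting the secants through a point gives $n^2\leq d+1$. If $d=n^2$, then (i) holds.

Otherwise $d=(n-1)(n+1)$ is a prime power, so $n=3$ and $d=8$. Then $S$ is a maximal arc of degree $4$ in $\PG(2,8)$. Each point off $S$ is on $7$ secants and on $2$ lines missing $S$. Thus the $10$ lines missing $S$ form a dual hyperoval, and $S$ is the set of points on none of them. Every hyperoval of $\PG(2,8)$ is a conic together with its nucleus \cite{Hf}. The design obtained from this hyperoval is $\RRR$; see \cite{Gr} or \cite[Section 2]{Na}. So (ii) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:steiner}]
Put $n=k-1$. We are in case (a) or (c), so $d\leq r\leq k^2+k+1$. The characteristic is positive by Proposition \ref{pr:frob}. If $\delta\geq2$, then $n\leq s$ and $s^2\leq d$, so $s\in\{k-1,k\}$. Propositions \ref{pr:proj} and \ref{pr:aff} give (iv).

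Let $\delta=1$. By Proposition \ref{pr:linear}, we may assume $S\subseteq\PG(2,s)$, where $s\leq r\leq s+1$. If $r=s+1$, then $S$ is a maximal arc of degree $k$. For $k\in\{s,s+1\}$ this is case (i). Ball, Blokhuis and Mazzocca \cite{BBM} proved that $\PG(2,s)$, $s$ odd, has no maximal arc of degree $1<k<s$, so otherwise (ii) holds.

If $r=s$, then every line of $\PG(2,s)$ meets $S$ in $0$, $1$ or $k$ points, and each point of $S$ is on exactly one tangent. By a theorem of G\'acs \cite{Ga}, such a set is an oval or a unital of $\PG(2,s)$. As $k\geq4$, we obtain (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:SG}]
This is case (b) of Proposition \ref{pr:subplane}, together with the bound $d<r+1$ of Corollary \ref{co:range}.
\end{proof}

\end{document}
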